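\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{reptheorem}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Lie Brackets, Lyapunov Spectra and Hyperbolic Rank}
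\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D25, 53C24, 37D40; Secondary 53C17}

\begin{abstract}
We give a short proof of the theorem of Connell, Nguyen and Spatzier on arithmeticity of the Lyapunov spectrum along a foliation carrying an invariant horizontal distribution. The Lyapunov exponents turn out to be the eigenvalues of a derivation of the symbol algebra. No closing property, transitivity or H\"older continuity is needed. We also give a direct proof of their principal geometric application, the local rigidity of higher hyperbolic rank. This proof is global: a closed manifold of higher hyperbolic rank with sectional curvatures $-1\le\kappa<0$ is locally symmetric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism that preserves a nonintegrable distribution also preserves the brackets of its sections, and this forces resonances among Lyapunov exponents. Connell, Nguyen and Spatzier \cite{CNS} developed this theme through the tangent cones of Carnot-Carath\'eodory metrics, building on work of Mitchell \cite{Mitchell}, Pansu \cite{Pansu} and Margulis-Mostow \cite{MM}. Their main theorem \cite[Theorem 1.6]{CNS} gives a criterion for the Lyapunov spectrum to be an arithmetic progression. Their main geometric application \cite[Theorem 1.14]{CNS} is the local rigidity of quaternionic and octonionic hyperbolic metrics among metrics of higher hyperbolic rank.

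In this paper we reprove both theorems from one observation. Modulo a suitable invariant subbundle, the Lie bracket is an invariant \emph{tensor}, and an invariant tensor vanishes on vectors whose growth rates do not match. This use of invariant tensors goes back to Kanai \cite{Kanai}, Feres-Katok \cite{FK} and Benoist-Foulon-Labourie \cite{BFL}. The two proofs are logically independent, and neither relies on a result of \cite{CNS}.

\subsection{Arithmeticity of the Spectrum}\label{subsec:intro_spec}

Let $X$ be a compact manifold with a $C^1$ diffeomorphism $f$, or with a $C^1$ flow whose time one map we call $f$. As in \cite{CNS}, we assume the following.
\begin{enumerate}
\item The dynamics preserves a foliation $\mc F$ with $C^\infty$ leaves and continuous tangent distribution $D$, and is $C^\infty$ along the leaves.
\item It preserves a continuous distribution $E\subseteq D$ that is \emph{uniformly $C^\ell$ along $\mc F$} for a large $\ell$. That is, $E$ has local frames whose leafwise derivatives up to order $\ell$ are continuous on $X$. (The value $\ell=2\dim D$ is more than enough.)
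\end{enumerate}
Put $E^{-1}=0$ and $E^0=E$, and let $E^i_x$ be spanned by the values at $x$ of the leafwise brackets of at most $i+1$ fields tangent to $E$. Let $\Omega$ be the set of points $x$ where $E$ is \emph{horizontal and generic}: near $x$ in its leaf, every $E^i$ has constant dimension and $E^r=D$ for some $r$. We always take the least such $r$. For $x\in\Omega$, the bracket turns
\[
\n_x=\bigoplus_{i=0}^r\n^i_x,\qquad \n^i_x=E^i_x/E^{i-1}_x,
\]
into an $(r+1)$-step Carnot Lie algebra, the \emph{symbol algebra} of Tanaka \cite{Tanaka}. For smooth $E$, it is the graded Lie algebra of the tangent cone of the leaf at $x$ (\cite{Mitchell,Bellaiche}, \cite[Chapters 4 and 8]{Montgomery}). We need this fact only to match our hypotheses with those of \cite{CNS}.

\begin{theorem}[Lyapunov Derivation]\label{thm:derivation}
Let $Y\subseteq\Omega$ be an invariant Borel set on which each $E^i$ has constant dimension, and let $\mu$ be a finite invariant measure carried by $Y$. For $\mu$-almost every $x$, there is an $\R$-diagonalizable graded derivation $\Lambda_x$ of $\n_x$ whose eigenvalues, with multiplicity, are the Lyapunov exponents of $f$ along $\mc F$ at $x$.
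\end{theorem}

A Carnot algebra $\n$ is \emph{asymmetric} if its graded automorphism group is compact modulo dilations. Equivalently, all graded automorphisms act on $\n^0$ as similarities of one inner product. Such an algebra has only the obvious $\R$-diagonalizable graded derivations, and the main theorem of \cite{CNS} follows.

\begin{theorem}[Arithmeticity of the Lyapunov Spectrum]\label{thm:arith}
Suppose that the algebras $\n_x$, $x\in\Omega$, are all isomorphic to one asymmetric $(r+1)$-step Carnot algebra. Let $\mu$ be a finite ergodic invariant measure with $\Supp(\mu)\cap\Omega\ne\emptyset$. Then there is $\lambda>0$ such that the Lyapunov exponents of $f$ along $\mc F$ are
\[
\log\lambda,\ 2\log\lambda,\ \dots,\ (r+1)\log\lambda,
\]
where $(i+1)\log\lambda$ is counted $\dim E^i-\dim E^{i-1}$ times. We have $\lambda>1$ exactly when some exponent along $\mc F$ is positive, for instance when $\mc F$ is an unstable foliation.
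\end{theorem}

The proof in \cite{CNS} compares the Carnot derivative with the ordinary derivative at periodic points, by revisiting the proof of the Margulis-Mostow differentiation theorem. It then passes to general measures through Kalinin's periodic approximation \cite{Kalinin}. For this it assumes topological transitivity, a closing property, and transverse H\"older continuity of $\mc F$ and $df|_D$. Our proof needs none of these hypotheses. Its ingredients are the Leibniz rule, the Oseledets theorem and Poincar\'e recurrence. Remark \ref{rem:compare} discusses two points in the wording of \cite[Theorem 1.6]{CNS}, including the sign of $\log\lambda$.

\subsection{Rigidity of Higher Hyperbolic Rank}

A Riemannian manifold has \emph{higher hyperbolic rank} if each geodesic carries a nonzero perpendicular Jacobi field which, wherever it is nonzero, spans a plane of curvature $-1$ with the geodesic. Hamenst\"adt \cite{Hamenstadt} proved that closed manifolds of higher hyperbolic rank with $\kappa\le-1$ are locally symmetric. Connell, Nguyen and Spatzier conjectured the same for $\kappa\ge-1$, and proved it for $-1\le\kappa\le-\frac14$ \cite{CNS0}. Constantine \cite{Constantine} had earlier treated nonpositive curvature in odd dimensions, and strongly pinched curvature in even dimensions.

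The local theorem \cite[Theorem 1.14]{CNS} covers a $C^3$ neighborhood of a quaternionic or octonionic hyperbolic metric. Near a complex hyperbolic metric, \cite[Theorem 1.15]{CNS} shows that the Liouville measure has maximal entropy. From this Humbert \cite{Humbert} deduced local rigidity in the $C^{3n/2+7}$ topology, where $n$ is the dimension. The recently announced solution of Katok's entropy conjecture \cite{OpenAI} would give the $C^3$ topology as well. We show that no closeness assumption is needed.

\begin{theorem}[Hyperbolic Rank Rigidity]\label{thm:rank}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold with sectional curvatures $-1\le\kappa<0$. If $M$ has higher hyperbolic rank, then $M$ is locally symmetric.
\end{theorem}

Negative curvature is a $C^2$ open condition, so we recover \cite[Theorem 1.14]{CNS} in a stronger form.

\begin{corollary}
Every closed real, complex, quaternionic or octonionic hyperbolic manifold $(M,g_0)$ has a $C^2$ neighborhood of smooth metrics in which each $g$ of higher hyperbolic rank with $\kappa_g\ge-1$ is locally symmetric.
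\end{corollary}

The argument in \cite{CNS} combines stability of the Brin-Pesin holonomy group, Pansu's asymmetry theorem, arithmeticity of the spectrum, and Butler's characterization of symmetric metrics by their Lyapunov spectra \cite{Butler}. We use none of these, nor any other characterization of symmetric spaces beyond their definition. Instead, two vanishing brackets give a fibration of each unit tangent sphere by great spheres and one matrix identity. From these we compute the Jacobi operator. The only nonelementary inputs are standard hyperbolic dynamics, Journ\'e's lemma and the Euler class of a circle bundle. The conjecture without the assumption $\kappa<0$ is not addressed here.

\section{Background}

\subsection{Algebra: The Symbol of a Distribution}\label{subsec:symbol}

Work near $x\in\Omega$ in its leaf. There $E^i$ is spanned by the brackets of at most $i+1$ fields from a frame of $E$. By the Jacobi identity and the Leibniz rule, if $\xi$ is a section of $E^i$ and $\eta$ is a section of $E^j$, then $[\xi,\eta]$ is a section of $E^{i+j+1}$. Since
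\[
[a\xi,\eta]=a[\xi,\eta]-(\eta a)\xi
\]
for functions $a$, the class of $[\xi,\eta](x)$ modulo $E^{i+j}_x$ depends only on the classes of $\xi(x)$ in $\n^i_x$ and $\eta(x)$ in $\n_x^j$. This defines the bracket $\n_x^i\times\n_x^j\to\n_x^{i+j+1}$. By construction, $\n_x^{i+1}=[\n_x^0,\n_x^i]$.

The dynamics preserves $E$ and commutes with leafwise brackets. Hence it preserves $\Omega$ and each $E^i$, and $df$ induces isomorphisms of graded Lie algebras $\n_x\to\n_{f(x)}$.

Iterated brackets of frame fields are continuous on $X$ by uniform $C^\ell$ regularity. So the functions $\dim E^i$, $i\le\dim D$, are lower semicontinuous on $X$. Over a subset of $\Omega$ on which they are constant, the $E^i$ and $\n^i$ are continuous vector bundles. The bracket of $\n$ is continuous there as well, as one sees in a local frame made of iterated brackets.

\subsection{Dynamics: The Oseledets Splitting}

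Let $f$ be an invertible map preserving a finite measure $\mu$. Let $A$ be an invertible linear cocycle over $f$ on a measurable normed vector bundle $V$, with $\|A^{\pm1}\|$ bounded. By the Oseledets theorem \cite{Oseledets}, almost every fiber splits as $V=\bigoplus_\alpha V_\alpha$, where
\[
\lim_{n\to\pm\infty}\tfrac1n\log\|A^nu\|=\alpha\qquad\text{for all }0\ne u\in V_\alpha .
\]
Consequently, for any $u\ne0$, the limit as $n\to+\infty$ is the largest $\alpha$ such that $u$ has a nonzero component in $V_\alpha$. The limit as $n\to-\infty$ is the smallest such $\alpha$. We write $\Lambda^V$ for the operator that is multiplication by $\alpha$ on $V_\alpha$.

\subsection{Geometry: The Geodesic Flow}\label{subsec:geodesic}

Let $M$ be closed and connected with $-1\le\kappa<0$, let $\pi:SM\to M$ be the unit tangent bundle, and let $\varphi_t$ be the geodesic flow. We recall some standard facts (see \cite{Ballmann,Paternain}). Write $\nabla$ for the Levi-Civita connection pulled back to $\pi^*TM$, and $v$ for the tautological section. We identify $\xi\in T_vSM$ with the pair $(a,b)=(d\pi\,\xi,\nabla_\xi v)$. If $\xi=(a,b)$ is a vector field and $\eta=(0,c)$ is a vertical one, then
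\begin{equation}\label{eq:bracket}
[\xi,\eta]=(-\nabla_\eta a,\ \nabla_\xi c-\nabla_\eta b).
\end{equation}
Indeed, $\nabla$ is torsion free, and the curvature term in $\nabla_{[\xi,\eta]}v$ vanishes because $d\pi\,\eta=0$.

Let $R_v=R(\cdot,v)v$ be the Jacobi operator on $v^\perp$. For a perpendicular Jacobi field $J$, we have $d\varphi_t(J(0),J'(0))=(J(t),J'(t))$. The derivative of $|J|^2+|J'|^2$ is $2\inner{(1-R_v)J,J'}$, which is at most $2(|J|^2+|J'|^2)$ in absolute value. Thus
\begin{equation}\label{eq:growth}
e^{-|t|}|\xi|\le|d\varphi_t\,\xi|\le e^{|t|}|\xi|\qquad\text{for }\xi\in v^\perp\times v^\perp .
\end{equation}
A bounded perpendicular Jacobi field on a complete geodesic is zero. The flow is Anosov, and the set $\mc G$ of vectors whose forward and backward orbits are both dense is dense in $SM$. The bundles $E^u$ and $E^s$ are the graphs of symmetric operators $U^+>0$ and $U^-<0$ on $v^\perp$. Along orbits these satisfy the Riccati equation $U'+U^2+R_v=0$.

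Parallel transport extends $\varphi_t$ to a flow $\Phi_t$ on the bundle of $k$-planes in $v^\perp$, and $\Phi_t$ is isometric on fibers. By \cite{BP,HPS}, it has continuous strong stable and unstable foliations with uniformly $C^\infty$ leaves. Each leaf projects diffeomorphically onto the corresponding leaf in $SM$. Together with the flow, this lifts the plaques of the weak stable foliation $W^{cs}$ and of the strong unstable foliation $W^u$. Sliding along the lifted plaques defines the \emph{holonomy} maps between fibers. Finally, we will need the following.

\begin{theorem}[Journ\'e \cite{Journe}]\label{thm:journe}
Consider two continuous transverse foliations of complementary dimensions with uniformly $C^\infty$ leaves. A function that is uniformly $C^\infty$ along both foliations is $C^\infty$.
\end{theorem}

\section{Resonances from Brackets}

In this section we prove Theorems \ref{thm:derivation} and \ref{thm:arith}. The first lemma is a form of the invariant tensor principle of \cite{FK}.

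\begin{lemma}\label{lem:resonance}
Let $V,V',W$ carry cocycles over $(f,\mu)$ as above, and let $B:V\times V'\to W$ be a measurable equivariant family of bilinear maps. Then $B(V_\alpha,V'_\beta)\subseteq W_{\alpha+\beta}$ almost everywhere. Likewise, a measurable equivariant family of linear maps $V\to W$ sends $V_\alpha$ into $W_\alpha$.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence, for almost every $x$ there is a constant $C$ such that $\|B_{f^nx}\|\le C$ for infinitely many positive and infinitely many negative $n$. Take $u\in V_\alpha$ and $u'\in V'_\beta$ over $x$, and let $w=B(u,u')$. For these $n$,
\[
\|A^nw\|\le C\,\|A^nu\|\,\|A^nu'\|.
\]
Letting $n\to+\infty$ shows that $w$ has no Oseledets component of exponent above $\alpha+\beta$. Letting $n\to-\infty$ shows that it has none of exponent below $\alpha+\beta$. For linear maps, take $V'$ to be the trivial line bundle.
\end{proof}

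\begin{proof}[Proof of Theorem \ref{thm:derivation}]
Fix a Riemannian metric on $X$. Over $Y$, give $E^i$ the induced norm and $\n^i$ the quotient norm. The cocycles induced by $df^{\pm1}$ on these bundles are bounded by $\sup\|df^{\pm1}\|$, so the Oseledets theorem applies to each of them. Set $\Lambda=\bigoplus_i\Lambda^{\n^i}$.

Lemma \ref{lem:resonance}, applied to the brackets $\n^i\times\n^j\to\n^{i+j+1}$, says that $\Lambda$ is a derivation. Applied to the two maps in
\[
0\to E^{i-1}\to E^i\to\n^i\to0,
\]
it says that $\Lambda^{E^i}$ restricts to $\Lambda^{E^{i-1}}$ and induces $\Lambda^{\n^i}$ on the quotient. Since $E^r=D$, the operators $\Lambda^D$ and $\Lambda$ have the same characteristic polynomial. The eigenvalues of $\Lambda^D$ are by definition the Lyapunov exponents along $\mc F$.
\end{proof}

The next lemma converts the condition on $\Supp(\mu)$ into a condition on $\mu(\Omega)$.

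\begin{lemma}\label{lem:open}
If $\dim E^i_x=n_i$ for all $x\in\Omega$ and all $i$, then $\Omega$ is open in $X$.
\end{lemma}

\begin{proof}
By lower semicontinuity, each point of $\Omega$ lies in an open foliation box $U$ on which $\dim E^i\ge n_i$ for all $i\le r$. In particular $E^r=D$ on $U$. A bounded, integer valued, lower semicontinuous function is locally constant on an open dense set. Hence $\Omega$ is dense in each plaque of $U$. Semicontinuity now gives $\dim E^i\le n_i$ on $U$. So every $E^i$ has constant dimension on $U$, and $U\subseteq\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
The invariant set $\Omega$ is open by Lemma \ref{lem:open} and meets $\Supp(\mu)$. By ergodicity it has full measure, so Theorem \ref{thm:derivation} applies with $Y=\Omega$.

The graded automorphism $\exp\Lambda_x$ acts on $\n_x^0$ as a similarity, by asymmetry. It is also diagonalizable with positive eigenvalues. Therefore $\Lambda_x$ is a scalar $\chi(x)$ on $\n_x^0$. Since $\Lambda_x$ is a derivation and $\n_x^{i+1}=[\n_x^0,\n_x^i]$, it is the scalar $(i+1)\chi(x)$ on $\n_x^i$. The Lyapunov exponents are invariant under the diffeomorphism or flow, so $\chi$ is constant almost everywhere. Take $\lambda=e^\chi$.
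\end{proof}

\begin{remark}\label{rem:compare}
(1) The conclusion of \cite[Theorem 1.6]{CNS} is written with $\lambda>1$. This tacitly assumes expansion along $\mc F$, which holds in all the applications there. Some such assumption is necessary. The slow stable distribution of a closed quaternionic hyperbolic manifold satisfies every stated hypothesis, and the exponents along the stable foliation are negative.

(2) In \cite{CNS}, membership in $\Omega$ also requires $E$ to be $C^\infty$ near the point in its leaf. When $E$ is $C^\infty$ along the leaves, as in all the applications there, the two definitions agree and Lemma \ref{lem:open} gives openness. For general $E$, that paper treats the smaller set as open, although finitely many derivatives do not control $C^\infty$ smoothness on nearby leaves. We do not claim that openness. Whenever the smaller set is open, or merely contains an invariant Borel set of positive measure, the proof above applies to it unchanged.
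\end{remark}

\section{Application: Global Rigidity of Higher Hyperbolic Rank}

Throughout this section $M$ satisfies the hypotheses of Theorem \ref{thm:rank}, and we keep the notation of Section \ref{subsec:geodesic}.

\subsection{A Smooth Bundle of Parallel Fields}

The spaces $\hE(v)$ below, their regular set, and the resulting splitting of $TSM$ come from \cite{CNS0}. The use of holonomy to transport planes of curvature $-1$ is due to Constantine \cite{Constantine}. The passage from holonomy invariance to smoothness is a known argument for frame flows (cf.\ \cite{CLMS}). We include the proofs.

\begin{lemma}\label{lem:F}
There is a $C^\infty$ bundle $v\mapsto F(v)\subseteq v^\perp$ over $SM$, of rank $k\ge1$, which is parallel along geodesics and on which $R_v=-1$.
\end{lemma}

\begin{proof}
Let $\hE(v)$ consist of those $w\in v^\perp$ whose parallel field $w(t)$ along the geodesic of $v$ lies in $\ker(R_{\varphi_tv}+1)$ for all $t\in\R$.

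We first show that $\hE(v)\ne0$. Fix $v_0\in\mc G$, and let $J$ be the Jacobi field along $v_0$ given by the rank condition. Since $R_v+1\ge0$, we have $(R_{\varphi_tv_0}+1)J(t)=0$. Thus $J''=J$, and $J=e^tw_++e^{-t}w_-$ with $w_\pm$ parallel. Reversing time if needed, assume $w_+\ne0$. Then $(R_{\varphi_tv_0}+1)w_+(t)\to0$ as $t\to\infty$. Given $v$, choose $t_j\to\infty$ such that $\varphi_{t_j}v_0\to v$ and $w_+(t_j)$ converges. The limit is a nonzero element of $\hE(v)$.

The set of pairs $(v,w)$ with $w\in\hE(v)$ is closed. Hence $\dim\hE$ attains its minimum $k\ge1$ on a nonempty open invariant set $\mc R$, and $\hE$ is continuous on $\mc R$.

Next we claim that for $v\in\mc G$ the leaves $W^{cs}(v)$ and $W^u(v)$ lie in $\mc R$, and that $\hE$ is holonomy invariant along them. Let $v'$ lie on the strong stable leaf of $v$, and let $h$ be the holonomy from $v$ to $v'$. Choose $t_j\to\infty$ with $\varphi_{t_j}v\to z\in\mc R$. Then $\varphi_{t_j}v'\to z$ too, so $v,v'\in\mc R$. Moreover, $\Phi_{t_j}\hE(v')$ and $\Phi_{t_j}h\hE(v)$ both converge to $\hE(z)$. As $\Phi_t$ is isometric on fibers, $\hE(v')=h\hE(v)$. Flow invariance extends this to $W^{cs}(v)$, and the unstable case is symmetric.

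Now take a local product box for $W^{cs}$ and $W^u$, and a point of $\mc G$ in it. Restrict $\hE$ to the $W^u$-plaque of this point and spread it over the box by $W^{cs}$-holonomy. The result is a continuous field of $k$-planes. By the claim, it agrees with $\hE$ at every point of $\mc G$ in the box. The same holds with the two foliations interchanged. Since $\mc G$ is dense, all these local fields fit together into one continuous field $F$ on $SM$, invariant under both holonomies. Thus $F$ is uniformly $C^\infty$ along $W^{cs}$ and $W^u$, and it is $C^\infty$ by Theorem \ref{thm:journe}. The two remaining properties pass from $\mc G$ to $SM$ by continuity.
\end{proof}

Set $L(v)=\R v\oplus F(v)$ and $H(v)=L(v)^\perp$. If $H=0$, then $\kappa\equiv-1$ and there is nothing to prove, so assume $H\ne0$. The bundle $H$ is parallel along geodesics and preserved by $R_v$. We therefore have a smooth $d\varphi_t$-invariant splitting
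\[
TSM=\R(v,0)\oplus F^+\oplus F^-\oplus S,\qquad F^\pm=\{(w,\pm w):w\in F\},\quad S=H\times H.
\]
On $F^\pm$, the map $d\varphi_t$ multiplies lengths by $e^{\pm t}$. In particular $U^\pm=\pm1$ on $F$, so the symmetric operators $U^\pm$ preserve $H$. Define the positive definite operator
\[
\Delta(v)=(U^+-U^-)|_{H(v)} .
\]
Our goal is to show that $\Delta=1$.

\subsection{Two Vanishing Brackets}

\begin{lemma}\label{lem:vanish}
Let $\xi,\eta$ be smooth vector fields near $v\in SM$.
\begin{enumerate}
\item If $\xi,\eta$ are sections of $F^+\oplus F^-$, then the $S$-component of $[\xi,\eta]$ is zero.
\item Let $\xi,\eta$ be sections of $S$. If $\xi(v)\in E^s$, then the $F^+$-component of $[\xi,\eta](v)$ is zero. If $\xi(v)\in E^u$, then its $F^-$-component is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, each of these components is a tensor $\tau(\xi,\eta)$. It is flow invariant, and it is bounded since $SM$ is compact. So for vectors $\xi,\eta$ at $v$ and $\zeta=\tau(\xi,\eta)$,
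\[
|d\varphi_t\,\zeta|\le C\,|d\varphi_t\,\xi|\,|d\varphi_t\,\eta|\qquad\text{for all }t\in\R .
\]
For (1), we may assume that each of $\xi,\eta$ lies in $F^+$ or in $F^-$. If they lie in the same bundle, the right side decays like $e^{-2|t|}$ in one time direction, and $\zeta=0$ by \eqref{eq:growth}. Otherwise the right side is bounded. Then $\zeta$ defines a bounded perpendicular Jacobi field, and again $\zeta=0$.

For (2), let $\xi\in E^s$ and $\zeta\in F^+$. By \eqref{eq:growth}, for $t\ge0$ we have $e^t|\zeta|\le C|d\varphi_t\,\xi|\,e^t|\eta|$. Letting $t\to\infty$ gives $\zeta=0$. The other case follows by letting $t\to-\infty$.
\end{proof}

Fix $x\in M$ and view $L$ as a map from the sphere $S_xM$ to the Grassmannian of $(k+1)$-planes in $T_xM$. Its derivative at $v$ in the direction $c\in v^\perp$ is the element $T_c\in\Hom(L(v),H(v))$ given by
\[
T_c\,z=(\nabla_{(0,c)}z)^H\qquad\text{for local sections $z$ of $L$},
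\]
where the superscript denotes the $H$-component. Note that $T_cv=c^H$.

Part (1) of Lemma \ref{lem:vanish} fibers $S_xM$ by great spheres. (Totally geodesic distributions on unit tangent spheres also appear in the work of Schmidt, Shankar and Spatzier on spherical rank \cite{SSS}.)

\begin{lemma}\label{lem:fibration}
Let $L_0$ be a value of $L$ on $S_xM$, and let $H_0=L_0^\perp$. Then $L(u)=L_0$ for all unit vectors $u\in L_0$. The image $\mc T\subseteq\Hom(L_0,H_0)$ of $dL_u$ is the same for all such $u$, and each evaluation map
\[
e_u:\mc T\to H_0,\qquad e_u(T)=Tu,
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Let $w,c$ be local sections of $F$. Then $(w,0)$ and $(0,c)$ are sections of $F^+\oplus F^-$. By \eqref{eq:bracket} and Lemma \ref{lem:vanish}(1), $T_cw=0$. Since $T_cv=c^H$ for every $c\in v^\perp$, the kernel of $dL_v$ is exactly $F(v)$.

Thus $L$ has constant rank on $S_xM$, and $L^{-1}(L_0)$ is a compact submanifold of dimension $k$. Because $u\in L(u)$, it is contained in the unit sphere of $L_0$. That sphere is a connected $k$-manifold, so the two coincide. By the constant rank theorem, the image of $dL_u$ is locally constant along this sphere, hence constant. Finally, $\mc T=\{T_c:c\in H_0\}$ at $u$, and $e_u(T_c)=c$.
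\end{proof}

For an orthonormal pair $v,w\in L_0$, that is, for a unit vector $w\in F(v)$, define
\[
Q_{v,w}=e_we_v^{-1}:H_0\to H_0 .
\]
Equivalently, $Q_{v,w}\,c=(\nabla_{(0,c)}w)^H$ for any extension of $w$ to a local section of $F$. Part (2) of Lemma \ref{lem:vanish} ties this operator to the dynamics.

\begin{lemma}\label{lem:identity}
The operator $Q=Q_{v,w}$ satisfies
\begin{equation}\label{eq:key}
2Q=\Delta(v)\,(Q-Q^*).
\end{equation}
\end{lemma}

\begin{proof}
Extend $w$ to a local section of $F$, and put $Pa=(\nabla_{(a,0)}w)^H$ for $a\in H(v)$. Let $\xi=(a,b)$ and $\eta=(0,c)$ be local sections of $S$, and write $[\xi,\eta]=(a',b')$. The fields $a,b,c$ are everywhere orthogonal to $w$. So \eqref{eq:bracket} gives, at $v$,
\begin{align*}
\inner{a',w}&=\inner{a,\nabla_\eta w}=\inner{Q^*a,\,c},\\
\inner{b',w}&=-\inner{c,\nabla_\xi w}+\inner{b,\nabla_\eta w}=\inner{-Pa-(Q-Q^*)b,\,c}.
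\end{align*}
By Lemma \ref{lem:vanish}(2), we have $\inner{a'+b',w}=0$ if $b=U^-a$ at $v$, and $\inner{a'-b',w}=0$ if $b=U^+a$ at $v$. Since $a(v)$ and $c(v)$ are arbitrary vectors in $H(v)$,
\[
Q^*-P-(Q-Q^*)U^-=0,\qquad Q^*+P+(Q-Q^*)U^+=0
\]
on $H(v)$. Adding these yields $2Q^*+(Q-Q^*)\Delta=0$, which is the adjoint of \eqref{eq:key}.
\end{proof}

\subsection{Computation of the Curvature}

The rest of the argument takes place in a single tangent space.

\begin{lemma}\label{lem:complex}
The operator $Q=Q_{v,w}$ satisfies $Q^2=-1$ and $1+Q^*Q=2\Delta(v)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:key}, the operator $\Delta^{-1/2}Q\Delta^{1/2}=\frac12\Delta^{1/2}(Q-Q^*)\Delta^{1/2}$ is skew-symmetric. So $Q$ is diagonalizable over $\C$ with purely imaginary eigenvalues. This holds for every orthonormal pair in $L_0$, in particular for $(v+w)/\sqrt2$ and $(w-v)/\sqrt2$. The operator of that pair is
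\[
(e_w-e_v)(e_w+e_v)^{-1}=(Q-1)(Q+1)^{-1}.
\]
If $i\sigma$ is an eigenvalue of $Q$, the corresponding eigenvalue of this operator has real part $(\sigma^2-1)/(\sigma^2+1)$. Hence $\sigma^2=1$, and $Q^2=-1$. It follows that
\begin{equation}\label{eq:skew}
Q-Q^*=(1+Q^*Q)\,Q .
\end{equation}
Substituting this in \eqref{eq:key} and cancelling $Q$ gives the second assertion.
\end{proof}

In the case $k=1$, the next proposition is akin to the theorem of Gluck and Gu \cite{GG} that volume preserving great circle flows on $S^3$ are Hopf flows. Computing a volume from an Euler class is an idea of Weinstein \cite{Weinstein}.

\begin{proposition}\label{prop:Delta}
Every $Q_{v,w}$ is orthogonal. Consequently $\Delta=1$.
\end{proposition}

\begin{proof}
The second assertion follows from the first by Lemma \ref{lem:complex}.

\emph{Case $k\ge2$.} Fix $T\in\mc T$. For an orthonormal pair $v,w\in L_0$, Lemma \ref{lem:complex} gives
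\[
|Tw|^2=|Q_{v,w}Tv|^2=\inner{(2\Delta(v)^{-1}-1)Tv,\,Tv},
\]
and the right side does not involve $w$. As $\dim L_0\ge3$, any two unit vectors of $L_0$ are orthogonal to a common unit vector $v\in L_0$. Hence $|Tu|$ is constant on the unit sphere of $L_0$. This says that $e_we_v^{-1}$ is orthogonal.

\emph{Case $k=1$.} Since $Q^2=-1$, we have $\dim H=2p$ with $p\ge1$. The sphere $S_xM=S^{2p+1}$ is simply connected, so the line bundle $F$ has a unit section $w$ over it. By Lemma \ref{lem:fibration}, the orbits of the vector field $w$ are great circles. Thus $w$ generates a free action of $\R/2\pi\Z$, whose quotient $B$ is a closed simply connected $2p$-manifold.

Let $\theta=\inner{w,\cdot}$ and $Q=Q_{v,w(v)}$. Then $\theta(w)=1$, and $d\theta(w,\cdot)=0$ because the orbits are unit speed geodesics. So $\theta$ is a connection form, and $d\theta/2\pi$ descends to a form representing the Euler class $e$ of $S^{2p+1}\to B$, up to sign. By the Gysin sequence, $e^p$ generates $H^{2p}(B;\Z)$. Therefore
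\begin{equation}\label{eq:euler}
\Big|\int_{S^{2p+1}}\theta\wedge(d\theta)^p\Big|=(2\pi)^{p+1}.
\end{equation}
On the other hand, $d\theta(c,c')=\inner{(Q-Q^*)c,c'}$ for $c,c'\in H$. Hence $\theta\wedge(d\theta)^p$ is $\pm\,p!\sqrt{\det(Q-Q^*)}$ times the round volume form. Let $s_1,\dots,s_{2p}$ be the singular values of $Q$. Their product is $\det Q=1$, so by \eqref{eq:skew}
\[
\det(Q-Q^*)=\prod_j(1+s_j^2)\ \ge\ \prod_j2s_j=4^p,
\]
with equality only if $Q$ is orthogonal. In particular the integrand in \eqref{eq:euler} has constant sign, and the left side of \eqref{eq:euler} is at least
\[
p!\,2^p\operatorname{vol}(S^{2p+1})=p!\,2^p\cdot\frac{2\pi^{p+1}}{p!}=(2\pi)^{p+1}.
\]
So equality holds at every point, and $Q$ is orthogonal. So is $Q_{v,-w(v)}=-Q$.
\end{proof}

\begin{reptheorem}{thm:rank}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold with sectional curvatures $-1\le\kappa<0$. If $M$ has higher hyperbolic rank, then $M$ is locally symmetric.
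\end{reptheorem}

\begin{proof}
By Proposition \ref{prop:Delta}, $U^+=U^-+1$ on $H$, and $H$ is parallel along geodesics. Subtracting the two Riccati equations on $H$ gives $(U^-+1)^2=(U^-)^2$. So $U^-=-\frac12$ on $H$, and the Riccati equation gives $R_v=-\frac14$ on $H$.

Recall that $R_v=-1$ on $F$. Hence every Jacobi field with $J(0)=0$ along a unit speed geodesic $\gamma$ has the form
\[
J(t)=s\,t\,\gamma'(t)+\sinh(t)\,w(t)+\sinh(t/2)\,c(t),
\]
where $s\in\R$, and $w$ and $c$ are parallel sections of $F$ and $H$. Thus $|J(-t)|=|J(t)|$. This means that at every $x\in M$ the geodesic symmetry $\exp_x(u)\mapsto\exp_x(-u)$ is a local isometry.
\end{proof}

\end{document}
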